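\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Identifiability in all but finitely many formats]{Identifiability of tensors up to the critical rank in all but finitely many formats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in all but finitely many balanced formats, counting all orders together, the general tensor of any rank below the critical value has a unique decomposition, apart from the known family $2\times2\times b\times b$ in rank $2b-1$. In the same range we determine the dimensions of all secant varieties. Thus the conjectures of Bocci--Chiantini--Ottaviani and of Abo--Ottaviani--Peterson have at most finitely many counterexamples.
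\end{abstract}

\maketitle

\section{Introduction}

When does a general tensor of rank $k$ in $\CC^{n_1}\otimes\dots\otimes\CC^{n_q}$ determine its $k$ decomposable summands? If it does, the format $(n_1,\dots,n_q)$ is called \emph{$k$-identifiable}. We assume $q\ge3$ and $2\le n_1\le\dots\le n_q$, and put
$$N=\prod n_i,\qquad d=1+\sum(n_i-1),\qquad k_c=N/d .$$
A count of parameters excludes identifiability above the critical value $k_c$.

The format is \emph{balanced} if $n_q\le\prod_{i<q}n_i-\sum_{i<q}(n_i-1)$. The other formats are treated in \cite[\S8]{BCO} and \cite[Theorem 4.4]{AOP}. For balanced formats, Bocci, Chiantini and Ottaviani \cite{BCO} predicted $k$-identifiability for every $k<k_c$, with one infinite family of exceptions and four sporadic ones. The parallel conjecture of Abo, Ottaviani and Peterson \cite{AOP} lists the secant varieties $S_k(X)$ of Segre varieties $X$ whose dimension is smaller than expected. We prove both statements up to a finite set.

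\begin{thm}\label{main}
There is an absolute constant $N_0$ such that the following holds for every balanced format with $N>N_0$. Exclude the cases
\begin{equation}\label{exc}
(3,b,b),\ b\text{ odd},\ k=\tfrac{3b-1}2;\qquad (2,2,b,b),\ k=2b-1 .
\end{equation}
\begin{enumerate}
\item[(i)] For every $k$, $\dim S_k(X)=\min(N,kd)-1$.
\item[(ii)] For every $k<k_c$, the format is $k$-identifiable.
\item[(iii)] If $k<k_c$ and the format is not $(2,b,b)$, a general multilinear form singular at $k$ general points of $X$ has Hessians of the least possible corank $\max(0,2n_q-d-1)$ at these points.
\end{enumerate}
\end{thm}

Both families \eqref{exc} are known to be defective \cite{Str,AOP}. The first has $k>k_c$, so only the second is an exception to (ii). We have not computed $N_0$, and the conjectures remain open for a finite set of formats.

Our technique is to specialize the points until their tangent spaces become dependent. The lost conditions come back in the limit as vectors that can be chosen freely. The Main Lemma \ref{ml} then shows that the limit of our singular form is a general member of a much larger linear system, where Hessians can be controlled. This works even when $S_k(X)$ is a hypersurface, so that the form is unique. The free vectors come from linearly dependent points (section \ref{long}), from the small defective Segre varieties themselves (section \ref{thick}), and from clusters of points on an elliptic curve (section \ref{thin}).

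We close with the earlier results. Statement (i) is known for $(n,n,n)$ \cite{Str,Lic} and for binary tensors \cite{CGG}, among other families. In \cite{BCO} identifiability is proved up to a fraction of $k_c$ depending on the format. Chiantini, Ottaviani and Vannieuwenhoven \cite{COV} verified the identifiability conjecture by computer for $N\le15000$. Massarenti and Mella \cite{MM}, improving on \cite{CM}, deduced $k$-identifiability from the non-defectivity of $S_{k+1}(X)$ when $k+1\le k_c$. Unless $k_c$ is an integer, this cannot reach the last rank below $k_c$, even if (i) is granted. Blomenhofer and Casarotti \cite{BlC} proved non-defectivity for $|k-k_c|\ge d$ in every format, and hence identifiability for $k\le k_c-d-1$. We use their stationarity argument, which goes back to {\AA}dlandsvik and Nenashev, and the splitting of a factor from \cite{Str,AOP}.

\section{Preliminaries}

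Write $b=n_{q-1}$, $c=n_q$, $B=\CC^b$, $C=\CC^c$ and
$$U'=\CC^{n_1}\otimes\dots\otimes\CC^{n_{q-2}},\qquad U=U'\otimes B,\qquad V=U\otimes C .$$
Let $Y',Y,X$ be the Segre varieties of $U',U,V$. Put $u'=\dim U'$, $u=\dim U$, $n'=\dim Y'$ and $m=\dim Y$, so that $d=c+m$. Points are identified with vectors, and $T_y$ is the affine tangent space. A \emph{translate} is an image under $\prod GL(n_i)$.

A \emph{fibre} is a subspace $y\otimes C$ with $y\in Y$. A \emph{double point} is a subspace $T_x=y\otimes C+T_y\otimes c'$ with $x=y\otimes c'\in X$. A \emph{problem} consists of $k'$ general double points $x_i=y_i\otimes c_i$ and $k-k'$ general fibres. Its \emph{solutions} are the forms $f\in V^*$ vanishing on all of them. We also view $f$ as a map $C\to U^*$. Put
$$e=u-k,\qquad j=e/m,\qquad \ell=ce-k'm .$$

\begin{defn}
A form singular at $x\in X$ is \emph{regular} at $x$ if its Hessian has corank $\max(0,c-m-1)$. A problem is \emph{good} if its space of solutions has dimension $\max(0,\ell)$ and, when $\ell>0$, the general solution is regular at $x_1$.
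\end{defn}

For $c>m$, regularity at $y\otimes c'$ means that $f(C)$ surjects onto $(T_y/y)^*$. In all cases the kernel of a regular Hessian is tangent to the fibre. Goodness can be checked on a specialization. The next criterion is a form of those in \cite{CC,COV}.

\begin{prop}\label{crit}
If a problem with $k'=k<u-m$ and $\ell>0$ is good, then $X$ is $k$-identifiable.
\end{prop}
\begin{proof}
Let $\sum x_i=\sum x_i'$ be general in $S_k(X)$. The sum map is generically finite, so both decompositions are general. By Terracini's lemma they have the same solutions. Let $f$ be a general one, and let $Z$ be the variety swept out by the solutions as the points vary. Differentiating the equations shows that $T_fZ$ is the annihilator of $\sum E_i$, where $E_i\subset T_{x_i}$ is the cone over the kernel of the Hessian. The same description holds for the $x'_i$. Hence $x_i'\in\sum E_i\subset\langle y_1,\dots,y_k\rangle\otimes C$. By the trisecant lemma \cite{CC}, $\langle y_1,\dots,y_k\rangle$ meets $Y$ only in the $y_i$. These are independent, so the decompositions coincide.
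\end{proof}

We often use the following standard fact.
\begin{equation}\label{kc}
\parbox{0.85\textwidth}{At a member of maximal rank of a family of bilinear forms, every derivative of the family vanishes on (left kernel)$\times$(right kernel).}
\end{equation}

\begin{lem}\label{avg}
If $\Theta\subset U$ is a subspace and $S$ is a general translate of a subspace of $U$, then $\dim(\Theta\cap S)\le\dim\Theta\cdot\dim S/u$.
\end{lem}
\begin{proof}
The trace of the product of the two orthogonal projections is at least $\dim(\Theta\cap S)$. Average over unitary translates and use Schur's lemma.
\end{proof}

We argue with sequences of problems and pass to subsequences freely. The symbols $O,o,\gtrsim,\asymp$ refer to the sequence, and all assertions concern its late terms.

\begin{defn}
A sequence of problems is \emph{admissible} if $m\to\infty$, $u'\ge3$, $e\ge m$, $b\le c=O(m)$, and it is of one of two kinds:
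\begin{itemize}
\item \emph{complete}: $k'=k$ and $|\ell|\le2d$;
\item \emph{reduced}: $k'\ge c\ge3m$, $|\ell|\le m$ and $u/e\to\infty$.
\end{itemize}
\end{defn}

In the complete case $j\asymp u/m$, and in the reduced case $k'=o(k)$. If $n'\gtrsim m$ then $u\gtrsim m^2$, since the factors of $Y$ fall into two groups of dimension $\gtrsim m$. If $c=o(m)$ then $u/m^4\to\infty$, since $u\ge c^{m/(c-1)}$.

\section{The Main Lemma}

The case $a=1$ of the following statement is close to Rado's theorem on independent transversals. Its last assertion is what gives access to Hessians.

\begin{lem}\label{ml}
Let $\phi_p:\Lambda\times S_p\to\CC^a$, $1\le p\le P$, be bilinear maps such that every $\phi_p(f,\cdot)$ is either zero or onto. Put $\Lambda_J=\{f:\phi_p(f,\cdot)=0\text{ for }p\in J\}$, and assume
\begin{equation}\label{rado}
\dim\Lambda_J\le(1-|J|/P)\dim\Lambda\quad\text{for all }J .
\end{equation}
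Then for general $\xi\in\prod S_p$ the space $\Lambda(\xi)=\{f:\phi_p(f,\xi_p)=0\text{ for all }p\}$ has dimension $\max(0,\dim\Lambda-aP)$. If this number is positive, these spaces cover a dense subset of $\Lambda$.
\end{lem}
\begin{proof}
Stratify $\{(f,\xi):0\ne f\in\Lambda(\xi)\}$ by $J=\{p:\phi_p(f,\cdot)=0\}$. The stratum $J$ has dimension at most
$$\textstyle\sum\dim S_p+(\dim\Lambda-aP)(1-|J|/P).$$
If $\dim\Lambda\le aP$, no stratum dominates $\prod S_p$, because the fibres are cones. Otherwise all fibres have dimension at least $\dim\Lambda-aP$, so the general pair lies in the stratum $J=\emptyset$. That stratum is a vector bundle over a dense open subset of $\Lambda$.
\end{proof}

\begin{rem}\label{sym}
The function $J\mapsto\operatorname{codim}\Lambda_J$ is increasing and submodular. If it is invariant under a transitive group of permutations, and $\Lambda_J=0$ for the full index set, then \eqref{rado} follows by summing over the translates of $J$. It is also enough that the indices split into classes of equal size, each with these two properties: use the class containing the most elements of $J$.
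\end{rem}

Here is a first source of free vectors.

\begin{lem}\label{circ}
Fix $R\ge2$ and let $u'\to\infty$. There are $y_0,\dots,y_r\in Y$, with $r$ bounded, whose only linear relation is $\sum y_i=0$, such that $T_{y_i}\cap\langle y_0,\dots,y_r\rangle=\langle y_i\rangle$ and $S=\sum T_{y_i}$ has dimension at least $Rm$. For general $\xi\in S$, the space $\langle y_0,\dots,y_r,\xi\rangle$ is a limit of spans of general points tending to the $y_i$.
\end{lem}
\begin{proof}
Choose a Segre subvariety $Y_0\subset Y$ of bounded format which still spans at least $2R$ dimensions when any one factor is omitted. It is not of minimal degree. A general linear section of complementary dimension is reduced and in linearly general position. It spans a vector space of some dimension $r$, and we take $r+1$ of its points. Any $r$ of them are general in $Y_0$, so each of the $m-\dim Y_0$ normal directions contributes at least $2R$ to $\dim S$. Finally, moving $y_i$ with velocity $v_i\in T_{y_i}$ adds $\xi=\sum v_i$ to the limit.
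\end{proof}

We call a translate of this set an \emph{$R$-circuit}, with \emph{tangent span} $S$. To \emph{complete} a circuit is to add a general $\xi\in S$ to its span.

\section{One long factor}\label{long}

\begin{prop}\label{A}
Reduced problems with $j$ bounded and $c\ge3e$ are good.
\end{prop}
\begin{proof}
Here $u/m\to\infty$, so $u'\to\infty$. Fix a large constant $R$ and put $g=(2R+1)(m+1)$. Specialize some fibres to $g$ general circuits whose tangent spans have dimension at least $2(e+g)$. Let $U^+$ be the quotient of $U$ by the span of all $k$ points.

The circuits span $O(m)=o(u)$ dimensions, and the other points are general. So Lemma \ref{avg} gives three facts: $\dim U^+=e+g$; every tangent span maps onto $U^+$; and $\sum_{i\le2R+1}T_{y_i}$ meets the span of the other points trivially. By Lemma \ref{circ} the problem therefore specializes to
$$f:C\to G^\perp\subset(U^+)^*,\qquad f(c_i)\perp\bar T_i\quad(i\le k'),$$
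where $G\subset U^+$ is a general subspace of dimension $g$, and $\bar T_i$ is the image of $T_{y_i}$, of dimension $m$. This problem is still symmetric in the $k'$ points.

Write $U=U_1\otimes U_2$ with both dimensions tending to infinity, and $y_i=v_i\otimes w_i$. For a set $I\not\ni1$ of $R$ indices, $\bar T_1\cap\sum_I\bar T_i$ lies in the span of the $v_1\otimes w_i$ and $v_i\otimes w_1$, $i\in I$. Hence
\begin{equation}\label{hook}
\textstyle\bar T_1\cap\sum_I\bar T_i\cap\sum_{I'}\bar T_i=0\quad\text{for two disjoint such sets }I,I'.
\end{equation}

If there is no nonzero solution we are done. Otherwise let $f$ be a general one. Put $F=f(C)$, $K_i=F\cap\bar T_i^\perp$ and $L_i=\bar T_i\cap F^\perp$, of dimensions $\iota,\kappa,\lambda$. Put also $\rho=m-\lambda=\iota-\kappa$ and $h=e-\iota\ge\lambda$. The $c_i$ span $C$, so $F=\sum K_i$ and $\kappa\ge1$. It suffices to prove $\lambda=0$. Indeed $f$ is then regular, and the equations are independent, because by \eqref{kc} a relation $\sum\eta_i\otimes c_i\equiv0$ modulo $G\otimes C$ has $\eta_i\in L_i$.

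Suppose $\lambda>0$. Let $\mathcal F$ be the variety of the spaces $F$ as $G$, the $c_i$ and $f$ vary. These data depend on at least $ge+k'c+\ell$ parameters. Given $F$, they depend on at most $c\iota+gh+k'(c-\rho)$. So
\begin{equation}\label{low}
\dim\mathcal F\ge g\iota+ch-k'\lambda .
\end{equation}

By \eqref{kc}, a tangent vector to $\mathcal F$ is a map $s:F\to(F^\perp)^*$ with $s(K_i)\perp L_i$. By symmetry we can choose $\rho$ vectors, from spaces $K_i$ with $i$ in a set $I$ of size at most $\rho$, which form a basis of $F/K_p$ for every $p\notin I$. Put $H=\sum_{p\notin I}L_p$ and $\lambda'=\dim(H+L_i)/H$ for $i\in I$. The restriction of $s$ to $F\times H$ is determined by its values on the $\rho$ vectors. Each value vanishes on some $L_i\cap H$. Thus
$$\dim\mathcal F\le\iota(h+g-\dim H)+\rho(\dim H-\lambda+\lambda').$$
The increments of $\dim(L_1+\dots+L_p)$ are non-increasing, and the first $R$ of them are at least $\lambda/2$ by \eqref{hook}. So $\dim H\ge R\lambda/2+m\lambda'$. Comparing with \eqref{low},
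\begin{equation}\label{cmp}
(c-\iota)h+\kappa R\lambda/2\le(k'-\rho)\lambda .
\end{equation}
In particular $h=O(\lambda)$, with a constant independent of $R$.

Now $m(h-j\lambda)=\rho(h-\lambda)-\kappa\lambda\ge-\kappa\lambda$ and $k'\le cj+1$. Therefore
$$(c-\rho)h-(k'-\rho)\lambda\ \ge\ (c-m)(h-j\lambda)-\kappa\lambda-\lambda\ \ge\ -(c/m+1)\kappa\lambda .$$
With \eqref{cmp} this gives $R/2\le h/\lambda+c/m+1$, which is false for large $R$.
\end{proof}

\section{Thick formats}\label{thick}

In this section we prove:

\begin{prop}\label{B}
Admissible problems with $j\to\infty$ and $\max(j,n')\gtrsim m$ are good.
\end{prop}

A \emph{type} is an irreducible family of subspaces of $V$ of equal dimension, stable under translation. Its members are \emph{pieces}. For a collection of general pieces, let $M$ be the sum of the dimensions of the types that occur. The \emph{slack} is $\dim V$ minus the sum of the dimensions of all the pieces. Solutions are defined as before. Part (a) of the next lemma is the argument of \cite{BlC}, for several types.

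\begin{lem}\label{stat}
{\rm(a)} If the slack is at least $M^2$, the pieces are independent. If it is less than $-M^2$, they span $V$.

{\rm(b)} If $c\ge b$, the slack is at least $3M^2$, and $T_x$ is a piece, then the general solution is regular at $x$.
\end{lem}
\begin{proof}
A \emph{step} consists in adding one general piece of each type.

(a) Suppose a piece $Q$ meets the span of the others. The intersection $K$ is unchanged by one of the first $M$ steps. Then $K$ does not depend on the pieces added last. By symmetry it depends on $Q$ alone. The spaces $K(Q)$ span a nonzero invariant subspace, which must be $V$, and they lie in the span of the other pieces. So a dependent collection spans $V$ after fewer than $M$ steps. This gives the first assertion. For the second, first remove up to $M$ pieces of each type.

(b) Independence persists for $2d$ steps. The Hessian of $f$ is $f\circ II$, where $II$ is the second fundamental form, with values in $V/T_x$. Its generic rank is unchanged by one of the first $d$ steps. Let $E$ be the kernel for a general solution after that step. By \eqref{kc}, $II(E,E)$ lies in the span of the pieces even if any one piece other than $T_x$ is omitted. By independence $II(E,E)=0$, so $E$ is tangent to a single factor of $X$.

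Apply the same argument, during the next $d$ steps, to the block of the Hessian which pairs one factor with all the others. Since $II$ is injective on that tensor product, the block has maximal rank. Hence $E=0$, or else the factor is $\PP(C)$ and $\dim E=c-m-1$. Regularity persists when pieces are removed.
\end{proof}

\begin{lem}\label{cyc}
Let $\dim C=w$, and let the collection contain $s\ge M+M^2/w$ fibres. If the slack is at least $wM$, the pieces are independent. If it is at most $-wM$, they span $V$. If $S\subset U$ is a general translate and the slack is at least $w(M+\dim S)$, then for every $0\ne\zeta\in C$ the space $S\otimes\zeta$ imposes at least $(s/u)\dim S$ conditions on the solutions.
\end{lem}
\begin{proof}
Set the fibres aside. Add pieces, or remove them in the second case, until the number of each type is divisible by $w$. We can arrange that the slack without the fibres is at least $M^2$, and that it is at least $sw$, at most $sw$, or at least $(s+\dim S)w$ in the three cases. These pieces are independent by Lemma \ref{stat}.

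Divide them into $w$ groups of the same composition, indexed by $l\in\mathbb Z/w$. Let $(\epsilon_i)_{i\in\mathbb Z/w}$ be a basis of $C$. Move the $l$-th group by $\epsilon_i\mapsto\tau^{[i-l]}\epsilon_i$, where $[\,\cdot\,]$ is the residue in $\{0,\dots,w-1\}$. Multiplying $\tau$ by a primitive $w$-th root of unity $\omega$ acts on all the pieces as $\operatorname{diag}(\omega^i)$. So the limit of the solution spaces for $\tau\to0$ has the form $\bigoplus\Lambda_i\otimes\epsilon_i^*$. By cyclic symmetry the spaces $\Lambda_i\subset U^*$ have equal dimension.

General points of $Y$ impose the maximal number of conditions on each $\Lambda_i$. This proves the first two claims. For the third, $S$ imposes at least $(s/u)\dim S$ conditions on $\Lambda_i$ by Lemma \ref{avg}. It still does so after $s$ general points are imposed, since $\dim\Lambda_i\ge s+\dim S$. Thus the claim holds in the limit for all $\zeta$. It is an open condition, because $\PP(C)$ is complete.
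\end{proof}

\subsection*{Cells}
We need degenerate configurations whose free vectors each impose one condition. We call their spans \emph{cells}.

\emph{First kind, for $j\gtrsim m$.} If $q\ge4$, take three general double points in a Segre subvariety $(\PP^1)^4\subset X$. If $q=3$, then $n_1\ge j\to\infty$, and we take five in a $\PP^2\times\PP^3\times\PP^3$. These secant varieties have defect one \cite{AOP}, and the points stay independent when a factor is omitted. So the tangent spaces to $X$ satisfy exactly one relation $\sum v_i=0$. Moving the points adds to the limit span a general vector of $S_p=\sum_iII(v_i,T_{x_i})$.

Some $v_i$ has a nonzero component along some factor. After omitting any other factor, $v_i$ is not in the span of the three or five points. So each normal direction in those other factors contributes to $S_p$. Hence $S_p$ has dimension at least $n'-O(1)\to\infty$ modulo the cell, counting only directions of $Y$.

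\emph{Second kind, for $j=o(m)$.} Here $n'\gtrsim m$, so the problem is reduced. Take a double point $y\otimes c'$ and $h$ fibres whose points $y_p$ lie on lines of $Y$ through $y$, in independent directions. Each $y_p\otimes c'$ lies in the double point. Moving $y_p$ adds to the limit a general vector of $S_p=T_{y_p}\otimes c'$, independently for each $p$. This space has dimension at least $n'$ modulo the cell.

Specialize part of the problem to cells, with $P$ free vectors in all, keeping $x_1$ general. Let $\Lambda$ be the solution space of the resulting collection, whose slack is $\ell+P$. By Lemma \ref{ml} and Remark \ref{sym}, the original problem is good provided that:
\begin{enumerate}
\item[(1)] the pieces are independent;
\item[(2)] the general $f\in\Lambda$ is regular at $x_1$;
\item[(3)] the pieces span $V$ after each cell is enlarged by one of its spaces $S_p$, chosen in the same position in all cells.
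\end{enumerate}

If $j/m\to\infty$, then $k'/d^2\to\infty$. Take $\lfloor k'/10\rfloor$ cells of the first kind. Then $M=O(d)$, and Lemma \ref{stat} gives (1)--(3).

From now on $j=O(m)$. Then $c\asymp m$, and there is a constant $\varepsilon>0$ with $u\ge\varepsilon m^2$ and $k\ge4\varepsilon u$. Take either $\lfloor k'/20\rfloor$ cells of the first kind, or $\lfloor k'/2\rfloor$ cells of the second kind with $h\asymp m/j$ small enough that $P\le k/10$. In both cases $P\asymp m^2$.

\subsection*{Circuits and blocks}
Choose a constant $R$ with $\varepsilon Rm>c+4m$. To prove (1) and (2), specialize further some of the remaining points $y_i$ to $g$ general $R$-circuits, which we call \emph{main}. In the complete case use double points and take $g=Km$, with $K$ a large constant. In the reduced case use fibres and take $g=2e$. This involves $o(k)$ points. In the limit each circuit is completed, contributing $\xi\otimes C$.

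Now split $C=\bigoplus C_t$ into \emph{blocks} of dimension $w$ or $w+1$, where $w$ is a constant chosen last. Move the $C$-components of each double point and of each cell into one block. Distribute each type evenly, and send the points of a circuit to distinct blocks.

The collection splits into one collection in each $U\otimes C_t$. A piece sent to another block leaves there only its \emph{vertical part}, the span of its points of $Y$ (and of $\xi$) tensored with $C_t$. Each block contains at least $k/2$ general fibres. It has $M\le K_0m$ with $K_0$ absolute, and slack $\sigma\asymp wm$ with constants independent of $w$. So Lemma \ref{cyc} applies for large $w$.

The same splitting, without circuits, proves (3). Indeed, enlarging the cells lowers the slack of each block by an amount whose ratio to $wm$ tends to infinity.

\begin{lem}\label{block}
For large $w$ the pieces of a block are independent. Moreover, if $S$ is the tangent span of a main circuit and $0\neq\zeta\in C_t$, then $S\otimes\zeta$ imposes more than $c$ conditions on the solutions of the block.
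\end{lem}
\begin{proof}
Write $C$ for $C_t$ and $w$ for its dimension. For the second claim, omit the piece of the circuit, which has dimension at most $2m$. Then $S$ is a general translate, and it suffices to find $\varepsilon\dim S-m$ conditions. We may assume $\sigma>\dim S+w$.

Take a constant $R'$, large compared with $w$, and put $\kappa=\lceil2j/(\varepsilon R')\rceil$. Then $\kappa w\le m$ and $\kappa wK_0m\le e/4$. Specialize some fibres to $g'=K_0m+\dim S$ auxiliary $R'$-circuits, with tangent spans $S'_\alpha$. Let $\Lambda_0$ be the solution space before these are completed. By Lemma \ref{cyc}:
\begin{itemize}
\item $\dim\Lambda_0=\sigma+g'w$;
\item independence persists if any $\kappa$ auxiliary circuits are completed;
\item $S\otimes\zeta$ imposes at least $\varepsilon\dim S$ conditions on $\Lambda_0$.
\end{itemize}

\emph{Claim: for any $\kappa$ auxiliary circuits and any nonzero $\zeta_\alpha\in C$, the spaces $S'_\alpha\otimes\zeta_\alpha$ span $\Lambda_0^*$.}

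Suppose not, and fix these circuits. The $\zeta_\alpha$ involve at most $\kappa w$ parameters. So, after discarding at most $\kappa w$ other pieces, the failure occurs for a fixed tuple $(\zeta_\alpha)$ and general remaining pieces. The set of such tuples in $\PP(C)^\kappa$ is closed and $GL(C)$-stable. It therefore contains one with all $\zeta_\alpha$ equal to a single $\zeta$.

The vertical parts of the remaining pieces span a subspace of codimension at most $2e$ in $U$. Set aside $s\ge\varepsilon u$ general fibres, and add the $S'_\alpha$ one at a time. By Lemma \ref{avg}, each adds at least $\varepsilon R'm$ dimensions as long as the codimension exceeds $s$. So the codimension drops to $s$ or less, and the general fibres fill up $U$. Thus $U\otimes\zeta$ is spanned.

The images of the remaining pieces in $U\otimes(C/\zeta)$ have slack at most $\sigma+g'w+e/4-e$. This is less than $-wM$, because $j\to\infty$. They span by Lemma \ref{cyc}, and the claim is proved.

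Now consider relations
$$\textstyle\eta\otimes\zeta+\sum_\alpha\xi_\alpha\otimes\zeta_\alpha=0\ \text{ in }\Lambda_0^*,\qquad\eta\in S,\quad\xi_\alpha\in S'_\alpha .$$
If at least $\kappa$ of the $\zeta_\alpha$ are nonzero, the claim shows that this imposes $\sigma+g'w$ conditions on $(\xi_\alpha)$. The data $\eta,\zeta,\zeta_\alpha$ depend on fewer parameters than that. So for general $(\xi_\alpha)$, every relation involves fewer than $\kappa$ circuits. Taking $\eta=0$ gives independence. For fixed $\zeta$ the relations form a vector space, so together they involve fewer than $\kappa$ circuits. Hence completing the circuits lowers the number of conditions imposed by $S\otimes\zeta$ by at most $\kappa w\le m$. We conclude by semicontinuity.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{B}]
Lemma \ref{block} gives (1). It also shows that a general solution $f$ induces an injection $C\to S^*$ for each main circuit. Otherwise let $\zeta\ne0$ be in the kernel. By \eqref{kc} all solutions vanish on $S''\otimes\zeta$, where $S''=S\cap f(C)^\perp$ has codimension less than $c$ in $S$. This contradicts the lemma in a block where $\zeta$ has a nonzero component.

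Undo the splitting. Let $\Lambda^+$ be the solution space when the main circuits are not completed. The injectivity just proved makes the projection of $\{(f,(\xi)):f\in\Lambda^+,\ f(\xi\otimes C)=0\}$ to $\Lambda^+$ a submersion at a general solution. So the general $f\in\Lambda^+$ is a limit of elements of $\Lambda$. It remains to see that it is regular at $x_1$.

In the complete case the cells are of the first kind, and the slack exceeds $Kmc\ge3M^2$ for large $K$. So Lemma \ref{stat}(b) applies.

In the reduced case the vertical parts have codimension $3e$ in $U$. Split $C$ again, but send nothing to a set of blocks of total dimension between $m$ and $m+w$. Since $c\ge3m$, every block has slack at least $we$, and the pieces are independent by Lemma \ref{cyc}. On the empty blocks $f$ is an arbitrary map to the annihilator of the vertical parts. So $f(C)$ surjects onto $(T_{y_1}/y_1)^*$.
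\end{proof}

\section{Two long factors}\label{thin}

\begin{prop}\label{C}
Consider admissible problems with $n'=o(m)$ and $j=o(m)$. Assume that either $j\to\infty$, or they are complete and $u'$ is bounded. Then they are good, apart from \eqref{exc}.
\end{prop}

Here $b\sim m\asymp c$. We use vector bundles on an elliptic curve \cite{At}. Every bundle is the direct sum of its semistable factors, and tensor products of semistable bundles are semistable. A semistable bundle has $h^1=0$ if its slope is positive, $h^0=0$ if it is negative, and $h^0\le\rk$ if it is zero. A general bundle with given rank and determinant is a sum of distinct stable bundles of equal slope.

\subsection*{Specialization to an elliptic curve}

\begin{lem}
There is an elliptic curve $D\subset Y'$ with $U'^*\cong H^0(D,L)$, where $L=\cO_D(1)$.
\end{lem}
\begin{proof}
We add the factors one at a time, starting from a line bundle of degree $n_1$. Suppose $L_1$, of degree $u_1$, works for the previous factors, and the next is $\CC^n$. Let $E$ be a sum of $n-1$ general line bundles of degree $u_1$. Then $n$ general sections of $E$ give a sequence $0\to E^*\to\cO^n\to L_2\to0$. As $E^*\otimes L_1$ has no cohomology, $\CC^n\otimes H^0(L_1)\cong H^0(L_1\otimes L_2)$.
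\end{proof}

Put $a=n'-1$. The normal space $A_z$ of $D$ in $Y'$ has dimension $a$, and differentiation embeds it in $H^0(L(-2z))^*$.

Attach $k$ general vectors of a vector space $W$ to points of $D$. The vectors attached to one point $z_l$ form a \emph{cluster}. We require them to be independent, with span $W_l$. Let $W^+\supset W\otimes\cO$ be the bundle of sections with simple poles at the $z_l$ and residues in $W_l$. It has degree $k$. With $w=\dim W$, consider the condition
\begin{equation}\tag{$*$}
\parbox{0.8\textwidth}{all clusters have size less than $\frac12\min(w,k-w)$, or at least eight have size in $(w/2,3w/4]$.}
\end{equation}

\begin{lem}\label{hecke}
{\rm(a)} Under $(*)$, $W^+$ is a general bundle with its determinant.

{\rm(b)} If $(*)$ holds without the first cluster, then the residue map $W^+_{z_1}\to W_1$ is a general quotient of the fibre.

{\rm(c)} If $(*)$ holds for the images of the other clusters in $W/W_1$, then $W_1$ is a general subspace of $H^0(W^+(-z_1))$.
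\end{lem}
\begin{proof}
(a) Only scalars preserve all the $W_l$. In the first case of $(*)$ we may assume $2w\le k$, since Gale duality preserves this property. In the second case pass to the annihilators of the eight subspaces. Either way we get a dimension vector of a star quiver in the fundamental region, with negative Tits form. Its general representation has only scalar endomorphisms \cite{Kac}.

By Serre duality, a functional vanishing on the image of the Kodaira--Spencer map $\bigoplus\Hom(W_l,W/W_l)\to H^1(\operatorname{End}_0W^+)$ is a traceless endomorphism of $W^+$ which has no residues as a rational endomorphism of $W\otimes\cO$. It is constant and preserves the $W_l$, so it is zero.

(b) Here $W^+$ is a general modification at $z_1$ of a general bundle, and the stack of such modifications is irreducible.

(c) The bundle $W^+$ is an extension of the general bundle $(W/W_1)^+$ by $W_1\otimes\cO(z_1)$. Changing the lifts of the other vectors gives every extension class, because $H^1(\cO(z_1))=0$. The stack of these extensions is irreducible.
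\end{proof}

The next count is in the style of Hirschowitz and Schofield; see \cite{BR} for related statements.

\begin{lem}\label{pair}
Let $\cG,\cM$ be general bundles of ranks $c\ge b$, and put $\chi=\chi(\cG,\cM)$. Then $\dim\Hom(\cG,\cM)=\max(0,\chi)$. If $\chi>0$, the maps of rank $\rho$ form a locus of dimension at most $\rho\chi/b$, and the general map is onto at a prescribed point.
\end{lem}
\begin{proof}
We may assume $\chi\ge0$. On an elliptic curve the stacks of coherent sheaves have dimension $0$, and $\chi$ is antisymmetric. So maps with kernel $N$, image $E$ and cokernel $Q$ of given numerical types form a stack of dimension
$$-\chi(E,N)-\chi(Q,E)=\chi(\cG,E)+\chi(E,\cM)\le\rho\chi/b,$$
where we used $\mu(\cG)\le\mu(E)\le\mu(\cM)$. This bounds the fibre over a general pair. So there are no nonzero maps if $\chi=0$, and the general map has rank $b$ if $\chi>0$. The last claim follows by translation on $D$.
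\end{proof}

Specialize $y_p$ to $z_p\otimes b_p$ with $z_p\in D$. Let $\cE=B^+$ and $\cG=C^+$ be given by the $k$ vectors $b_p$ and the $k'$ vectors $c_p$. Put $\cM=\cE^*\otimes L$, so that $H^0(\cM)=\langle y_1,\dots,y_k\rangle^\perp$. For distinct $z_p$, a form $f:B\otimes C\to H^0(L)$ is a solution exactly when
\begin{equation}\label{eqs}
f\in\Lambda:=\Hom(\cG,\cM),\qquad f(\nu,b_p,c_p)=0\quad(\nu\in A_{z_p},\ p\le k').
\end{equation}
Indeed, $f$ extends to $\cE\otimes\cG$ if and only if $f(b_p,\cdot)$ and $f(\cdot,c_p)$ vanish at $z_p$ and $f(b_p,c_p)$ vanishes there doubly.

These equations vary continuously when the double points come together in clusters. After that, $\Lambda$ depends only on the spans $B_l,C_l$. \emph{The bases $b_p,c_p$ of these spans are our free vectors.} Under $(*)$ the pair $(\cG,\cM)$ is general up to a common twist, even with $z_1$ fixed, because $\det(\cG^*\otimes\cM)$ moves with $z_2$. We have $\chi=\ell+k'a$. Put
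$$\gamma=\mu(\cG)=k'/c\sim j,\qquad\delta=\mu(\cM)-\gamma=\chi/(bc).$$
Since $\gamma\le\mu(\cE)=u'-\gamma-\delta$, we have $\gamma\le u'/2$ if $\chi>0$. If $j\to\infty$, then $a\to\infty$ and $\delta\sim\gamma a/b$. If $u'$ is bounded, then $\delta=O(1/b)$.

A nonzero $\nu\in H^0(L(-2z))^*$ defines an extension
$$0\to L^{-1}(z)\to\cP_\nu\to\cO(-z)\to0 .$$
Let $-1-r(\nu)$ be its maximal slope. If $\cP_\nu$ is semistable, then $r(\nu)=u'/2-1\ge1/2$. Otherwise $r(\nu)\ge1$ is the least degree of a divisor $\Delta$ such that $\nu$ factors through restriction to $\Delta$.

\subsection*{The case $j\to1$}
Here the problem is complete, $u'$ is bounded, $t=e-m=o(b)$, and $k/e\to u'-1$. If $t=0$, each $T_{y_p}$ surjects onto $U/\langle y_1,\dots,y_k\rangle$ and there is nothing to prove. Let $t\ge1$. Goodness passes to larger $c$ when $\ell>0$, and to smaller $c$ when $\ell\le0$. So we may assume that $c^\sharp=k-c$ is $\lceil kt/e\rceil$ or $\lceil kt/e\rceil-1$.

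Let $\cK$ be the kernel of the evaluation $H^0(\cM)\otimes\cO\to\cM$. It has rank $r_0=t+a$ and degree $-e$. It is general, like $\cM$, since this construction is an autoequivalence of the derived category \cite[Ch.~14]{Pol}. By semistability, any family of more than $e/r_0$ fibres $\cK_z$ spans $H^0(\cM)$, and any family of fewer than $e/r_0$ is independent. Let $c_p^\sharp\in C^\sharp=\CC^{c^\sharp}$ be the Gale dual of the $c_p$. Writing $f_p=f(c_p)$, we have
\begin{equation}\label{gale}
\Lambda=\ker\Big(\bigoplus_p\cK_{z_p}\to H^0(\cM)\otimes C^\sharp,\quad(f_p)\mapsto\sum f_p\otimes c_p^\sharp\Big).
\end{equation}

Since $\mu(\cM)<3/2$, we have $H^0(\cM\otimes\cP_\nu)=0$. So any nonzero $f_p\in\cK_z=H^0(\cM(-z))$ and nonzero $\nu\in A_z$ give a nonzero functional on $H^0(\cE(-z))$. We use clusters of size $o(b)$ and at least $r_0+a-1$. By Lemma \ref{hecke}(c), none of these functionals vanishes on $B_l$. Thus $f(\cdot,\cdot,c_p):B_l\to A_{z_l}^*$ is onto unless $f_p=0$, and Lemma \ref{ml} applies with $S_p=B_l$. We must check that $\Lambda$ has the expected dimension and satisfies \eqref{rado}. We also check that its general element maps each $C_l$ onto $\cK_{z_l}$. Then $f(C)=H^0(\cM)$, which gives regularity.

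\emph{Suppose $t$ is bounded.} Use clusters of the same size $i=\max(c^\sharp,2r_0-2)$. Leave the fewer than $i$ remaining points alone, and include their equations in $\Lambda$. As $i<(u'-1)r_0$, the number of clusters exceeds $e/r_0+1$. As $i\ge c^\sharp$, the map \eqref{gale} is onto even if we use all but one of the clusters and nothing else. So $\Lambda$ has the expected dimension, and the $f_p$ of one cluster can be prescribed freely. If the $f_p$ vanish on all the clusters, the few remaining ones vanish by independence. Remark \ref{sym} gives \eqref{rado}.

\emph{Suppose $t\to\infty$.} Use clusters of size $(0.6+o(1))c^\sharp$. This exceeds $r_0+a$, because $c^\sharp\sim(u'-1)t$. As $H^0(\cK)=0$ and $H^1(\cK)=H^0(\cM)$, formula \eqref{gale} says that $\Lambda=H^0(\cK\otimes(C^\sharp)^+)$. Lemmas \ref{hecke} and \ref{pair} show that $\dim\Lambda=\chi$, and that the residue $\sum f_p\otimes c_p^\sharp$ of a general section at $z_l$ has rank $r_0$. They also apply after deleting a set $J$ of at most $\chi/r_0+1=o(k)$ vectors. So $\dim\Lambda_J=\max(0,\chi-|J|r_0)$ for all $J$. Since $\chi\le kr_0$, this gives \eqref{rado}.

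\subsection*{Ranks of normal derivatives}
From now on $\gamma$ is bounded away from $1$. Divide the double points into clusters of sizes between $\varepsilon b$ and $2\varepsilon b$. Here $\varepsilon>0$ is a constant, small enough for all of Lemma \ref{hecke} to apply to $B$ and $C$. We may assume $\chi>0$. For a cluster point $z$, each $f\in\Lambda$ and $\nu\in A_z$ give a bilinear form $f_\nu$ on $H^0(\cE(-z))\times H^0(\cG(-z))$.

\begin{lem}\label{rank}
Let $f$ have image $E\subset\cM$ of rank $\rho$. Then $f_\nu$ is induced by the pairing
\begin{equation}\label{pairing}
H^0(E^*\otimes L(-z))\times H^0(E(-z))\to H^0(L(-2z))\xrightarrow{\ \nu\ }\CC
\end{equation}
through maps of corank $O(\delta\rho)$. For $\nu\ne0$,
$$\rk f_\nu\ge\begin{cases}\rho\,\big(\min(r(\nu),\gamma)-O(\delta+1)\big)&\text{if }\gamma\to\infty,\\ \rho\min(r(\nu),\gamma-1)-O(1)&\text{if $u'$ is bounded.}\end{cases}$$
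\end{lem}
\begin{proof}
All slopes of $E$ lie in $[\gamma,\gamma+\delta]$. Let $N'$ be the part of $\ker f$ with slopes at most $1$. The corank of $H^0(\cG(-z))\to H^0(E(-z))$ is at most $h^1(N'(-z))\le2\rk N'-\deg N'$. The bundle $\cG$ has a quotient which is an extension of $E$ by $N'$. Hence $\gamma\rk N'-\deg N'\le\delta\rho$, and the corank is $O(\delta\rho)$. The same argument applies to $\cE\to E^*\otimes L$, whose image has colength at most $\delta\rho$.

The pairing \eqref{pairing} is the connecting map for $E\otimes\cP_\nu$. Its kernel in $H^0(E(-z))$ is thus the image of $H^0(E\otimes\cP_\nu)$. We have $h^0(E(-z))\ge(\gamma-1)\rho$. The two slopes of $\cP_\nu$ are $-1-r(\nu)$ and a number at most $-u'/2\le-\gamma$. So the part of $E\otimes\cP_\nu$ of positive slope has at most $\rho\max(0,\gamma-1-r(\nu))+2\delta\rho$ sections. The part of slope zero has at most $2\rho$. Its sections are maps to $\cM$ from summands of $\cP_\nu^*$ with slope in $[\gamma,\gamma+\delta]$, so they also span at most $2\delta b+2$ dimensions. This gives both bounds.
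\end{proof}

\begin{lem}\label{rand}
There is a constant $\eta>0$ with the following property. Let $W\subset\Lambda$ be the locus of maps of a given rank. Let $R,h\ge1$ and $g\le\eta\min(R,b)$. Consider the $f\in W$ for which there are $A'\subset A_{z_l}$ of dimension $h$, and $B'\subset B_l$, $C'\subset C_l$ of codimension $g$, with
$$f(A'\otimes B'\otimes C')=0,\qquad\rk f_\nu\ge R\ \text{ for all }0\ne\nu\in A' .$$
They form a set of dimension at most $\dim W-\eta b\min(R,hb)$.
\end{lem}
\begin{proof}
We may assume $h\le\lceil R/4\rceil$. By Lemma \ref{hecke}(c) it suffices to fix $f$ and to bound the codimension of the offending pairs $(B_l,C_l)$ in the product of the two Grassmannians.

Fix also $A'$. Put $i=\dim B'$, and choose a basis $c_1,\dots,c_i$ of $C'$ one vector at a time. Let $\Theta_p$ be the span of the functionals $f_\nu(\cdot,c_{p'})$ with $\nu\in A'$ and $p'\le p$. If $\dim\Theta_i\ge\min(R/4,hi/2)$, then $B'$ satisfies $i\dim\Theta_i$ conditions. Otherwise at least $i/2$ of the $c_p$ satisfy $f_\nu(\cdot,c_p)\in\Theta_{p-1}$ for some $\nu\ne0$. Each such condition has codimension at least $R-R/4-(h-1)\ge R/2$. In both cases there are at least $i\min(R,hi)/4$ conditions. The choices of $A',B',C'$ give back at most $ha+2g\dim B_l$, and $a=o(b)$.
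\end{proof}

Let $Z_l(f)\subset\PP(B_l)\times\PP(C_l)$ be the common zero locus of the $f_\nu$, $\nu\in A_{z_l}$.

\begin{lem}\label{dom}
Exclude \eqref{exc}. For general bases, the solution space of \eqref{eqs} has dimension $\max(0,\ell)$. If $\ell>0$, the general solution $f$ is general in $\Lambda$, and the $(b_p,c_p)$ are general points of components of the $Z_l(f)$.
\end{lem}
\begin{proof}
Suppose the solution space has dimension $\ell'\ge\max(1,\ell)$. Let $\Sigma\subset\Lambda$ be swept out by the solutions as the bases vary, and let $\rho$ be the rank of a general $f\in\Sigma$. Let $g_p\le a$ be the codimension of $Z_l(f)$ at $(b_p,c_p)$. Then
\begin{equation}\label{sig}
\textstyle\ell'+\sum g_p\le\dim\Sigma\le\rho\chi/b .
\end{equation}
If all $g_p=a$, equality holds throughout, because $\chi=\ell+k'a$, and the lemma follows. So suppose $g=\min g_p=a-\kappa$ with $\kappa\ge1$. Then $\Sigma$ has codimension at most $k'\kappa=o(\kappa b^2)$.

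Take a general point of a component of codimension $g$. The $\nu$ for which $f_\nu$ is singular there form a space of dimension at least $\kappa$. The Hessians of these forms vanish on the tangent space of the component, so the forms have rank at most $g$ on $B_l\times C_l$. By \eqref{kc} they all vanish on one $B'\times C'$, with both factors of codimension $g$. The $\nu$ with $r(\nu)<\kappa/4$ lie on a secant cone of $D$ of dimension less than $\kappa/2$. So we find $A'$ of dimension $h=\lceil\kappa/2\rceil$ with $f(A'\otimes B'\otimes C')=0$ and $r(\nu)\ge\kappa/4$ on $A'\setminus0$. Let $K$ be a large constant.

\emph{Case 1: $\gamma\to\infty$ and $\kappa\ge K(\delta+1)$.} By Lemma \ref{rank} we can take $R=\rho\min(\kappa,\gamma)/8$. By \eqref{sig}, $g=O(\rho a/b)$, so Lemma \ref{rand} applies. If $R\ge hb$, it gives $\Sigma$ codimension $\gtrsim\kappa b^2$, a contradiction. If $R<hb$, it gives $\dim\Sigma\le O(\rho\gamma a)-\eta bR$. This is negative, since $b\delta\sim\gamma a$ and $a=o(b)$.

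\emph{Case 2: $\gamma\to\infty$ and $\kappa<K(\delta+1)$.} Now $\kappa=o(a)$, so $\rho\ge b/2$ by \eqref{sig}. We claim that $\rk f_\nu\gtrsim\kappa b$ on $A'\setminus0$. Lemma \ref{rand} then gives codimension $\gtrsim\kappa b^2$ again.

If $r(\nu)\ge K(\delta+1)$, the claim follows from Lemma \ref{rank}. Otherwise $\nu$ generates the dual of $\cO_\Delta$ for a divisor $\Delta$ of degree $r(\nu)=o(\gamma)$. The sections of $\cE(-z)$ and $\cG(-z)$ surject on $\Delta$. So $\rk f_\nu$ is the length of the image of $f|_\Delta$. It is at least the corresponding length for a subdivisor $\Delta_0$ of degree $s=\min(\lceil\kappa/4\rceil,\lceil\delta\rceil)\gtrsim\kappa$.

If $\delta<1/2$, then $s=1$. The image $E$ has colength at most $\delta\rho$ in its saturation, so $f$ has rank at least $\rho/2$ at every point.

If $\delta\ge1/2$, the restriction of $\Lambda$ to $\Delta_0$ has rank at least $sbc/2-b$. The $b\times c$ matrices over $\cO_{\Delta_0}$ with image of length $\lambda$ depend on at most $(b+c)\lambda$ parameters. So the $f$ whose image has length at most $sb/10$ on some $\Delta_0$ form a set of codimension at least $sbc/4$. This set cannot contain $\Sigma$, and the claim follows.

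\emph{Case 3: $u'$ is bounded.} Here $\dim\Sigma=O(\rho)$. If $\rho\to\infty$, we can take $R\gtrsim\rho$, and Lemma \ref{rand} gives a contradiction. So $\rho$ and $\dim\Sigma$ are bounded. By \eqref{sig}, $\ell\le O(1)$ and $g=0$. Lemma \ref{rand} with $R=h=1$ then shows that $f_\nu=0$ for all $\nu\in A_z$, at some cluster point $z$.

Since $\delta\to0$ and $\rho$ is bounded, $E$ is semistable of slope $\mu\in(1,u'/2]$, and the coranks in Lemma \ref{rank} are zero. So \eqref{pairing} vanishes for $E$, and hence for a stable subbundle $\cP\subset E$ of slope $\mu$.

Suppose $\cP$ is a line bundle. Products of the two spaces of sections span at least $u'-3$ dimensions, out of $h^0(L(-2z))=u'-2$. So $a=1$, $u'=4$ and $\deg\cP=2$. The divisor of the tangent plane at $z$ leaves finitely many choices for $\cP$.

Suppose $\rk\cP\ge2$. The inequality $h^0(\cP\otimes\cP_\nu)\ge(\mu-1)\rk\cP$ forces $\cP_\nu$ to be semistable and $\cP=\cP_\nu^*$. It then reads $1\ge u'-2$, so $u'=3$.

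In both cases $n'=2$, and $\cM$ contains one of finitely many stable bundles of slope $u'/2$. As $\cM$ is general, $\mu(\cM)>u'/2$. That is, $\epsilon=u'b-2k\ge1$. But
$$2\ell=u'b(c-b-1)+\epsilon(b+c+1)\le O(1).$$
So $c=b$ and $\epsilon\le u'/2$. These are exactly the cases \eqref{exc}.
\end{proof}

\subsection*{The Hessian}
\begin{proof}[End of the proof of Proposition \ref{C}]
Let $\ell>0$ and let $f\in\Lambda$ be general. The estimates of Cases 2 and 3, with $\kappa=1$ and $\rho=b$, give $\rk f_\nu\gtrsim b$ for all $\nu\ne0$. By Lemma \ref{rand}, each such $f_\nu$ has rank greater than $10n'$ on $B_1\times C_1$. Hence $Z=Z_1(f)$ is a normal, irreducible complete intersection which dominates both factors. The same holds for its intersection with $\PP(B^0)\times\PP(C^0)$, for any subspaces $B^0\subset B_1$ and $C^0\subset C_1$ of codimension $n'$. By Lemma \ref{dom}, the points $(b_p,c_p)$, $1\le p\le i$, of the first cluster are general in $Z$.

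Separate all the clusters along $D$, with $z_p=\tau\lambda_p$ in a local coordinate for the first one, and $\lambda_1=0$. By Lemma \ref{dom}, $f$ is a limit of solutions $f_\tau$. Use the local frame of $\cE$ formed by the $b_p/(z-z_p)$ and by constant vectors, and similarly for $\cG$. In this frame the vector $b_1+\sum_{p>1}\beta_pb_p$ has coordinates $\xi_1=z$ and $\xi_p=-z_p\beta_p$, up to terms of higher order. Define $\eta_p$ in the same way on the side of $C$, and rescale the normal coordinates $\nu$ by $\tau$. Then the Hessian of $f_\tau$ at $x_1$ tends to the restriction to the hyperplane $\xi_1=\eta_1$ of
$$\varphi(\xi,\eta)+\sum_{p=2}^iw_p\big(\xi_pf(\nu,b_p,c_1)+\eta_pf(\nu,b_1,c_p)\big),\qquad w_p=-1/\lambda_p .$$
Here $\varphi$ is the pairing $f$ on $\cE_{z_1}\times\cG_{z_1}$. It has rank $b$ by Lemma \ref{pair}.

Adding a term $\nu_0(\xi_1-\eta_1)$, in place of restricting, does not change the corank. The form becomes
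\begin{equation}\label{Q}
\varphi(\xi,\eta)+\langle(\nu_0,\nu),\ \theta\xi+\theta'\eta\rangle,
\end{equation}
where $\theta:B_1\to\CC^{n'}$ and $\theta':C_1\to\CC^{n'}$ are composed with the residue maps. These maps are general by Lemma \ref{hecke}(b). So for general $(\theta,\theta')$ the corank of \eqref{Q} is $\max(0,c-b-n')=\max(0,c-m-1)$. The pairs with this corank form an open cone $\Omega$, and we must show that our pair lies in it.

By openness we may take $w_p=1$ for $2\le p\le n'$, and $w_p=0$ for $p>n'$. Then $\theta$ maps $b_1,\dots,b_{n'}$ to a basis and kills the other $b_p$, and likewise for $\theta'$. Fix the first $n'$ points. As the others vary in $Z$, they span a general pair $(B^0,C^0)$. So $(\theta,\theta')$ is general in an affine space, whose direction consists of the pairs vanishing on the first $n'$ points.

This direction meets $\Omega$. Indeed, the pairs $(B^0,C^0)$ together with $n'$ independent points of $Z$ contained in them form an irreducible family, which dominates both $Z^{n'}$ and the product of the Grassmannians. Since $\Omega$ is an open cone, the affine space meets it too.
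\end{proof}

\section{General formats}

\begin{proof}[Proof of Theorem \ref{main}]
The only balanced formats with $u'=2$ are $(2,b,b)$. For them, (i) and (ii) follow from the diagonalization of a general pencil. So let $u'\ge3$.

Balancedness gives $k_c\le u-m$. By Terracini's lemma and Proposition \ref{crit}, it suffices to show that the problems with $k'=k$ are good, apart from \eqref{exc}. Goodness passes to smaller $k$ if $\ell>0$, and to larger $k$ if $\ell\le0$. So we need only the nearest non-exceptional value of $k$ with $k<k_c$, and the nearest with $k\ge k_c$. For these, $|\ell|\le2d$ and $e\ge m$.

Suppose infinitely many of these problems are not good. Since $N\le u^2\le4^m$, they contain a sequence with $m\to\infty$.

If $c=O(m)$, the sequence is admissible and complete. When $j$ is bounded, $u=O(m)$, so $u'$ is bounded and Proposition \ref{C} applies. When $j\to\infty$, Proposition \ref{B} or \ref{C} applies to a subsequence. Either way we have a contradiction.

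If $c/m\to\infty$, then $k/e\to\infty$. Fix an integer $p\ge3$, with $p\ge3j$ if $j$ is bounded. Split $C$ into one summand of dimension $c_0\in[pm,2pm)$ and others of dimension $pm$. Move each $c_i$ into a summand; the point then acts as a fibre on the other summands. Give each summand of dimension $pm$ a quota of $pe$ double points. Give the first summand a quota of $\lceil c_0j\rceil-1$ if $\ell>0$, and $\lceil c_0j\rceil$ otherwise.

With these numbers of double points, and $k$ points in all, the problems on the summands are admissible and reduced. They are good by Proposition \ref{A}, \ref{B} or \ref{C}. If $\ell\le0$, there are enough points to meet all the quotas, so there is no nonzero solution. If $\ell>0$, all points fit within the quotas, so the equations are independent. Put $x_1$ in the first summand. As $c_0>m$, that summand already makes $f(C)$ surject onto $(T_{y_1}/y_1)^*$. So the original problem is good, a contradiction.
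\end{proof}

\begin{cor}
In all but finitely many balanced formats the generic rank is $\lceil k_c\rceil$, except for $(3,b,b)$ with $b$ odd, where it is $\lceil k_c\rceil+1$.
\end{cor}

\begin{rem}
The known balanced cases with $k<k_c$ which are not identifiable are the following \cite{BCO,COV}.
$$\begin{array}{c|ccccc}
\text{format}&(2,2,b,b)&(3,4,4)&(4,4,4)&(3,6,6)&(2,2,2,2,2)\\ \hline
k&2b-1&5&6&8&5
\end{array}$$
By \cite{COV} and Theorem \ref{main}, any further case has $15000<N\le N_0$.
\end{rem}

\end{document}
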